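**PATHWISE UNIQUENESS FOR REFLECTING BROWNIAN MOTION IN PLANAR LIPSCHITZ DOMAINS WITH A SMALL EXCEPTIONAL SET**

Claude

*Autonomous unpublished manuscript*

> **Abstract.** We prove pathwise uniqueness for the Skorokhod equation in a planar Lipschitz domain with arbitrary Lipschitz constant, provided the boundary points near which the constant cannot be taken equal to one form a set of Hausdorff dimension zero. Dimension zero is optimal: for every $d>0$, uniqueness fails in some Lipschitz domain whose boundary is real analytic outside a set of dimension less than $d$.

Let $D\subset\mathbb R^2$ be a Lipschitz domain, either bounded or equal to the region above a graph. Write $\mathbf n(x)$ for the inward unit normal, which exists at almost every $x\in\partial D$. Reflecting Brownian motion in $D$ is described by the Skorokhod equation

$$X_t=x_0+W_t+\int_0^t\mathbf n(X_s)\,dL_s,\qquad t\ge0.\tag1$$

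Here $W$ is a planar Brownian motion relative to a filtration $\{\mathcal F_t\}$ satisfying the usual conditions. The processes $X$ and $L$ are continuous and adapted, $X$ takes values in $\overline D$, and $L$ is nondecreasing. The measure $dL$ gives no mass to the times when $X\in D$, nor to the times when $X$ lies in any given boundary set of zero length.

Pathwise uniqueness means that two solutions with the same $x_0$ and $W$ are indistinguishable, even if their filtrations differ. A solution is strong if it is adapted to the augmented filtration of $W$.

Call $x\in\partial D$ *exceptional* if it has no neighborhood in which $D$, in some orthonormal coordinates, is the region above the graph of a function with Lipschitz constant 1. The exceptional points form a closed set $E(D)$. We write $\dim$ for Hausdorff dimension.

**Theorem 1.** *For every $\lambda\ge1$ there is $d(\lambda)>0$ with the following property. If $\partial D$ is given locally by functions with Lipschitz constant $\lambda$ and $\dim E(D)<d(\lambda)$, then (1) has a strong solution and pathwise uniqueness holds. In particular, this is so in every Lipschitz domain with $\dim E(D)=0$.*

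**Theorem 2.** *For every $d>0$ there is a Lipschitz function, real analytic outside a compact set of dimension less than $d$, such that in the region above its graph pathwise uniqueness fails and (1) has no strong solution, for every starting point.*

Bass, Burdzy and Chen [BBC] proved pathwise uniqueness in the plane for Lipschitz constants less than 1. Bass and Burdzy [BB1] reached the constant 1, that is, they proved Theorem 1 when $E(D)$ is empty. We use their result away from $E(D)$. In higher dimensions, pathwise uniqueness is proved in [BB2] for $C^{1+\gamma}$ domains with $\gamma>1/2$. For oblique reflection in a quadrant it can fail [BB3].

Theorem 1 applies, for instance, to every Lipschitz domain whose boundary is $C^1$ outside a countable closed set. Together, the two theorems show that zero is the exact dimension threshold in the class of all planar Lipschitz domains. We do not find the best $d(\lambda)$ for a given $\lambda$. By Theorem 2 it tends to $0$ as $\lambda\to\infty$.

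We identify $\mathbb R^2$ with $\mathbb C$ and write $\mathbb H$ for the open upper half-plane. The letters $c,C$ denote positive constants that may change from line to line.

Suppose $D$ lies above the graph of a function with Lipschitz constant $\lambda=\tan\beta$. We use the following classical facts ([K], [P]). There is a conformal map $\varphi$ of $\mathbb H$ onto $D$ that extends to a homeomorphism of the closures, fixes $\infty$, and satisfies $|\arg\varphi'|\le\beta$. Both $\varphi$ and $\psi=\varphi^{-1}$ preserve boundary sets of zero length. Their derivatives have finite nonzero nontangential limits almost everywhere, and $\psi'\mathbf n=i|\psi'|$ almost everywhere on $\partial D$. By Beurling's projection theorem, $\psi$ is locally Hölder of order $1/2$ on $\partial D$.

Put $\sigma=1/\varphi'$ and consider the equation

$$U_t=U_0+\int_0^t\sigma(U_s)\,dW_s+i\ell_t.\tag2$$

Here $U$ takes values in $\overline{\mathbb H}$ and spends zero time on $\mathbb R$, while $\ell$ is continuous, nondecreasing, and increases only when $U\in\mathbb R$. A solution is a reflecting Brownian motion in $\mathbb H$ run with the clock $\int_0^t|\sigma(U_s)|^2ds$. Both the clock and $W$ can be recovered from that reflecting Brownian motion, so $U_0$ determines the joint law of $(U,W)$.

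**Lemma 3.** *If $X$ solves (1), then $U=\psi(X)$ solves (2). The converse holds if $\varphi'$ and $\sigma$ are bounded.*

**Proof.** For almost every $t$, the process $L$ is a.s. differentiable at $t$, so $X_{t+h}-X_t=W_{t+h}-W_t+O(h)$. By Blumenthal's law, $h^{-1/2}(W_{t+h}-W_t)$ lies in a fixed small disc about $-i$ for arbitrarily small $h$. If $X_t\in\partial D$, this would put $X_{t+h}$ below the graph. Hence $X$ spends zero time on $\partial D$.

Let $\theta_\varepsilon=1/(1+\varepsilon\psi')$. Then $|\theta_\varepsilon|\le1$, $|\arg\theta_\varepsilon|\le\beta$ and $|\psi'\theta_\varepsilon|\le1/\varepsilon$. Let $\psi_\varepsilon$ be the primitive of $\psi'\theta_\varepsilon$ that agrees with $\psi$ at a fixed point of $D$. The maps $\psi_\varepsilon\circ\varphi$ are 1-Lipschitz and tend to the identity, so $\psi_\varepsilon\to\psi$ locally uniformly on $\overline D$. Apply Itô's formula to $\psi_\varepsilon(X_t+i\eta)$ and let $\eta\downarrow0$. Bounded convergence gives

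$$d\psi_\varepsilon(X_t)=(\psi'\theta_\varepsilon)(X_t)\,dW_t+i(|\psi'|\theta_\varepsilon)(X_t)\,dL_t.\tag3$$

Stop $X$ when it leaves a bounded set. Then $\operatorname{Im}\psi_\varepsilon(X)$ is a submartingale bounded uniformly in $\varepsilon$, so its quadratic variation and its increasing part have bounded expectations. Since $\operatorname{Re}\theta_\varepsilon\ge|\theta_\varepsilon|\cos\beta$, Fatou's lemma shows that $\int|\psi'(X)|^2dt$ and $\int|\psi'(X)|\,dL$ have finite expectations. Dominated convergence in (3) now gives (2), with $d\ell=|\psi'(X)|\,dL$.

For the converse, apply Itô's formula to $\varphi(U_t+i\eta)$ and let $\eta\downarrow0$, noting that $\ell$ charges no set of zero length. This gives (1) with $dL=|\varphi'(U)|\,d\ell$. ∎

Now let $X,Y$ solve (1) with the same $W$ and the same filtration. Put $U=\psi(X)$, $V=\psi(Y)$, $Z=X-Y$ and $w=U-V$. Then

$$dw=(\sigma(U)-\sigma(V))\,dW+i(d\ell^U-d\ell^V).\tag4$$

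The first term is a conformal local martingale. We have $\operatorname{Im}w\le0$ when $\ell^U$ increases, and $\operatorname{Im}w\ge0$ when $\ell^V$ increases. Integrating $\varphi'$ from $V$ to $U$ shows that $|\arg(Z/w)|\le\beta$ whenever $w\ne0$.

**Lemma 4.** *There is $p=p(\lambda)>0$ such that, for every $\rho>0$ and every stopping time $S$, on $\{S<\infty\}$,*

$$\mathbf P\big(\text{after time }S,\ |w|\text{ enters }[\rho,\infty)\text{ before hitting }0\ \big|\ \mathcal F_S\big)\le2(|w_S|/\rho)^p.$$

**Proof.** Constants in this proof depend only on $\lambda$, and expectations are conditional on $\mathcal F_S$. We will see that $\mathbf E|w|^p$ can grow only by a factor $1+O(p^2)$ while $Z$ stays in a half-plane, and that it shrinks by a factor $1-cp$ whenever $Z$ turns through the vertical.

*Step 1.* Let $0<p\le1/4$. While $\operatorname{Re}Z\ge0$ and $Z\ne0$, we have $|\arg w|\le\pi/2+\beta<\pi$. By (4), the finite variation part of $\operatorname{Re}(w^p)$ is then

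$$p|w|^{p-1}\sin\big((1-p)\arg w\big)\,(d\ell^U-d\ell^V)\le0.$$

Also $\cos(p\pi)|w|^p\le\operatorname{Re}(w^p)\le|w|^p$. So if $T\ge S$ is a stopping time, and $\operatorname{Re}Z\ge0$ and $Z\neq0$ on $[S,T)$, then

$$\cos(p\pi)\,\mathbf E\big[|w_T|^p;\,T<\infty\big]\le|w_S|^p.\tag5$$

By symmetry, (5) also holds when $\operatorname{Re}Z\le0$ on $[S,T)$.

*Step 2.* Call a time *critical* if $\operatorname{Re}Z=0$, $Z\ne0$, and one of $X,Y$ is on $\partial D$. Suppose $S$ is critical. Put $h=|w_S|$ and $\eta=\frac14\cos\beta$, and let $S'$ be the first time after $S$ that $|U-U_S|$ or $|V-V_S|$ equals $\eta h$. We claim that, for small enough $p$,

$$\mathbf E|w_{S'}|^p\le\cos(p\pi)\,h^p.\tag6$$

We may assume that $X_S$ lies directly above $Y_S$. Then $V_S$ is real and $\operatorname{Im}U_S\ge4\eta h$. On $[S,S']$ we have $U\in\mathbb H$, $\operatorname{Im}w\ge2\eta h$ and $h/2\le|w|\le3h/2$. The finite variation part of $\log|w|$ is $-|w|^{-2}\operatorname{Im}w\,d\ell^V$, so

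$$\mathbf E\log(|w_{S'}|/h)\le-\frac ch\,\mathbf E(\ell^V_{S'}-\ell^V_S).\tag7$$

The Schwarz–Pick lemma for $\log\varphi'$ gives $|\varphi''(u)/\varphi'(u)|\le\alpha/\operatorname{Im}u$, where $\alpha=2\beta/\pi<1$. Put $J=|\varphi'(U_S)|$. It follows that $|\varphi'|\ge cJ$ on $\{|u-U_S|\le\eta h\}$, and that $|\varphi'(v)|\le CJ(h/\operatorname{Im}v)^\alpha$ for $|v-V_S|\le h$. Integrating, and using $\operatorname{Re}\varphi'\ge|\varphi'|\cos\beta$, we get

$$\begin{aligned}|\varphi(u)-X_S|&\ge 2c_1Jh&&\text{if }|u-U_S|=\eta h,\\ |\varphi(v)-Y_S|&\le CJh^\alpha|v-V_S|^{1-\alpha}&&\text{if }|v-V_S|\le\eta h.\end{aligned}\tag8$$

Let $S''$ be the first time after $S$ that $|W-W_S|=c_1Jh$. As long as $U$ is in its disc we have $X-X_S=W-W_S$, so $U$ cannot leave that disc by time $S''$. With probability $1/3$,
$$\operatorname{Im}(W_{S''}-W_S)\ge c_1Jh/2.$$
On this event $\operatorname{Im}(Y_{S''}-Y_S)\ge c_1Jh/2$ as well, because $\operatorname{Im}\mathbf n\ge0$. Then either $V$ has left its disc before $S''$, or (8) gives $|V_{S''}-V_S|\ge ch$. In both cases $\sup_{[S,S']}|V-V_S|\ge ch$.

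Let $\gamma_t=\int_S^t|\sigma(V_s)|^2ds$. Since $V_S$ is real, $|V-V_S|^2-2\gamma$ and $(\operatorname{Im}V)^2-\gamma$ are martingales on $[S,S']$. The first of these shows that $\mathbf E\gamma_{S'}\ge ch^2$. The second then gives

$$\mathbf E(\ell^V_{S'}-\ell^V_S)=\mathbf E\operatorname{Im}V_{S'}\ge\frac{\mathbf E(\operatorname{Im}V_{S'})^2}{\eta h}\ge ch.$$

By (7), the variable $\log(|w_{S'}|/h)$ has mean at most $-c_2<0$, and it takes values in $[-1,1]$. Hence $\mathbf E(|w_{S'}|/h)^p\le1-c_2p+p^2$. For $p\le c_2/6$ this is at most $1-5p^2\le\cos(p\pi)$, which proves (6).

*Step 3.* Let $S$ be arbitrary again, with $0<|w_S|<\rho/2$; the other cases are trivial. Put $S_0'=S$. Let $S_j$ be the first time from $S'_{j-1}$ on that is critical or at which $|w|\notin(0,\rho/2)$. In the latter case, stop. Otherwise define $S_j'$ from $S_j$ as in Step 2.

The process $Z$ is locally constant when both $X$ and $Y$ are in $D$. So on $[S'_{j-1},S_j)$ the sign of $\operatorname{Re}Z$ (positive, negative or zero) keeps its initial value. Set $\xi_j=\cos(p\pi)|w_{S_j}|^p$, with $\xi_j=0$ if $S_j=\infty$, and freeze $\xi_j$ once the procedure stops. By (5) and (6), $(\xi_j)$ is a nonnegative supermartingale with $\mathbf E\xi_1\le|w_S|^p$.

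During $[S_j,S_j']$ we have $|w|<\rho$, and $U$ or $V$ moves by $\eta|w_{S_j}|$. So the $S_j$ cannot accumulate before $w$ vanishes. If $|w|$ reaches $\rho$ before $0$, then some $\xi_j$ is at least $\cos(p\pi)(\rho/2)^p$. The maximal inequality finishes the proof, since $2^p/\cos(p\pi)\le2$. ∎

**Proof of Theorem 1.** Weak solutions exist ([BH], [BBC]). By the Yamada–Watanabe argument ([KS], Section 5.3.D), it suffices to prove uniqueness for two solutions with a common filtration. Every solution, whatever its filtration, is then the same adapted function of $W$.

The question is local. Extending a local boundary function by constants outside a compact interval creates at most two new exceptional points, so we may assume that $D$ lies above a graph. Take $d(\lambda)=p/2$, with $p$ from Lemma 4. The Hölder continuity of $\psi$ gives $\dim\psi(E(D))<p$.

Let $X_0=Y_0$. Fix $\rho>0$ and $R>|U_0|+\rho$, and let $\tau$ be the first time that $|U|$ or $|V|$ equals $R$. Cover the compact set $\psi(E(D))\cap[-R,R]$ by finitely many open discs $B_j$, with centers $s_j\in[-R,R]$ and radii $r_j<\rho/4$. We can make $\sum_jr_j^p\log(2R/r_j)$ as small as we wish.

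Put $T_0=0$. Let $\alpha_i$ be the first time from $T_{i-1}$ on that $U\in\bigcup_j\overline B_j$, and let $j(i)$ be the least index of a closed disc containing $U_{\alpha_i}$. Let $\alpha_i'$ be the next time that $U$ or $V$ leaves the doubled disc $2B_{j(i)}$. Let $T_i$ be the first time from $\alpha_i'$ on that $U=V$. By continuity these times do not accumulate.

Before $\tau$, the theorem of [BB1], applied in finitely many coordinate neighborhoods, shows that $U=V$ on $[T_{i-1},\alpha_i]$. On $[\alpha_i,\alpha_i']$ we have $|w|\le4r_{j(i)}$. Applying Lemma 4 at each $\alpha_i'$ gives

$$\mathbf P\Big(\sup_{t<\tau}|w_t|\ge\rho\Big)\le2\sum_j(4r_j/\rho)^p\;\mathbf E\,\#\{i:\alpha_i<\tau,\ j(i)=j\}.$$

For every $i$ counted here, except possibly the last, $U$ or $V$ crosses from $\overline B_j$ to the complement of $2B_j$ before $\tau$. Both $\log|U-s_j|$ and $\log|V-s_j|$ are time-changed Brownian motions while they are finite. So the expected number of such crossings is at most $C\log(2R/r_j)$. The right-hand side can therefore be made arbitrarily small. Letting $\rho\to0$ and $R\to\infty$ gives $X=Y$. ∎

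We turn to Theorem 2. We will take $\sigma=1+\kappa b$, where $b$ is a Blaschke product whose zeros accumulate on a thin Cantor set and $\kappa<1$ is close to 1. In suitable coordinates, the difference of two solutions is then almost a time-changed planar Brownian motion. This will let a small separation pass from each scale to the next larger one.

Fix an integer $m\ge2$ with $1/m<d$. We will choose first a large integer $N$ and then $\kappa\in[1/2,1)$. Put $\Lambda=N^m$ and $a_k=\Lambda^{-k}$, and define

$$\mathcal T_0=\{0\},\qquad\mathcal T_{k+1}=\{s+ja_k/N:\ s\in\mathcal T_k,\ 1\le j\le N\}.$$

The $N$ points arising from $s$ are its children. Points of $\mathcal T_k$ are at least $Na_k$ apart, and all descendants of $s\in\mathcal T_k$ lie in $[s,s+2a_k]$.

The *zeros of level $k$* are the points $s+ia_k$ with $s\in\mathcal T_k$. For $n\le\infty$ put

$$b_n(u)=\prod_{z\text{ of level}\le n}\frac{u-z}{u-\bar z},\qquad\sigma_n=1+\kappa b_n,\qquad\varphi_n(u)=\int_0^u\frac{dv}{\sigma_n(v)}.$$

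Since $\sum_kN^ka_k<\infty$, we have $b_n\to b_\infty$ uniformly on $\{\operatorname{Im}u\ge\eta\}$ for each $\eta>0$. The function $b_\infty$ extends analytically across $\mathbb R\setminus F$, where $F$ is the set of accumulation points of the zeros. For each $k$, the set $F$ is covered by $N^k$ intervals of length $2a_k$, so $\dim F\le1/m$.

The values of $\varphi_n'$ lie in the disc with diameter $[1/(1+\kappa),1/(1-\kappa)]$. By convexity, so do the difference quotients of $\varphi_n$. Thus $\varphi_n$ is bi-Lipschitz, uniformly in $n$, and maps $\mathbb H$ onto the region above a Lipschitz graph. Our domain is $D=\varphi_\infty(\mathbb H)$. Its boundary function is real analytic outside the compact set $\operatorname{Re}\varphi_\infty(F)$, which has dimension less than $d$.

Until the final proof, $n$ is finite and is dropped from the notation. No constant will depend on $n$. Since $\sigma$ is now Lipschitz on $\overline{\mathbb H}$, equation (2) has a unique strong solution. Define

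$$\Theta(u)=u-2i\operatorname{Im}\varphi(u),\qquad g=2\operatorname{Re}\varphi'-1=\frac{1-\kappa^2|b|^2}{|1+\kappa b|^2}>0.$$

If $U$ solves (2), then $d\varphi(U)=dW+i\varphi'(U)\,d\ell$. Therefore

$$d\Theta(U_t)=d\overline W_t+\kappa b(U_t)\,dW_t-i\,dA^U_t,\qquad A^U_t=\int_0^tg(U_s)\,d\ell_s.\tag9$$

The term $d\overline W$ cancels when we subtract two solutions with the same noise. Lemma 7 will show that $A^U$ is negligible.

For a zero $z$ of level $k$, let $G(z)$ and $G^*(z)$ be the closed discs with center $z$ and radii $\delta a_k$ and $5\delta a_k$. Let $G_k$ and $G_k^*$ be their unions over level $k$.

**Lemma 5.** *There is an absolute constant $\delta\in(0,1/10)$ such that the following holds for large $N$ and every zero $z$ of level $k\le n$. On $G^*(z)$ we have $|b|\le1/20$. For $u,v\in G^*(z)$,*

$$|b(u)-b(v)|\ge\frac{|u-v|}{8a_k},\qquad\big|\Theta(u)-\Theta(v)-\overline{(u-v)}\big|\le\frac{|u-v|}5.\tag{10}$$

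*Moreover, if $u\in G(z)$, $v\in\overline{\mathbb H}$ and $|\Theta(u)-\Theta(v)|\le\delta a_k$, then $v\in G^*(z)$.*

**Proof.** For another zero $z'$,

$$1-\Big|\frac{z-z'}{z-\bar z'}\Big|^2=\frac{4\operatorname{Im}z\operatorname{Im}z'}{|z-\bar z'|^2}.$$

The sum of these quantities over level $j$ is at most $C\Lambda^{j-k}$ if $j<k$, and at most $CN^{-2}$ if $j=k$. If $j>k$, grouping the zeros by their ancestors in $\mathcal T_k$ gives the bound $C(N/\Lambda)^{j-k}$. The total is at most $C/N$, so $|b'(z)|\ge1/(4a_k)$ for large $N$.

Within distance $a_k/2$ of $z$, Cauchy's estimates give $|b'|\le C/a_k$ and $|b''|\le C/a_k^2$. For small $\delta$ this yields the bound on $|b|$ and the first inequality in (10). The second follows from $|\varphi'-1|\le1/10$ on $G^*(z)$.

For the last assertion, note that $|\operatorname{Re}(u-v)|\le\delta a_k$, since $\operatorname{Re}\Theta(u)=\operatorname{Re}u$. So it suffices to show that $|\operatorname{Im}(v-u)|\le3\delta a_k$. Suppose that $\operatorname{Im}(v-u)>3\delta a_k$. Let $v'$ be the point directly below $v$ with $\operatorname{Im}(v'-u)=3\delta a_k$. Then $v'\in G^*(z)$, and (10) gives $\operatorname{Im}(\Theta(v')-\Theta(u))\le-2\delta a_k$. The vertical derivative of $\operatorname{Im}\Theta$ is $-g<0$, so the same bound holds with $v$ in place of $v'$. This is a contradiction. The case $\operatorname{Im}(v-u)<-3\delta a_k$ is handled in the same way. ∎

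For a given $k<n$ and a solution $U$ of (2), put

$$O_t=a_{k+1}^{-2}\int_0^t\mathbf 1_{G_{k+1}}(U_s)\,ds.$$

**Lemma 6.** *There is an absolute constant $t_0\ge1$ such that, for large $N$, all $\kappa$, and $U_0\in G_k$,*

$$\mathbf P\big(O_{t_0a_k^2}\ge\delta^2N\big)\ge9/10.$$

**Proof.** Let $U_0\in G(s+ia_k)$, and let $\tau$ be the exit time of $U$ from $\{|u-s|<Ra_k\}$, where $R\ge4$. Let $\mu$ be Lebesgue measure on the $N$ discs $G(z')$ belonging to the children of $s$. Its total mass is $|\mu|=\pi\delta^2Na_{k+1}^2$. Let $I$ be the time spent in these discs before $\tau$, measured with the clock $|\sigma(U)|^2dt$.

The Green function of reflecting Brownian motion in the half-disc is obtained by reflection from that of the disc. It shows that the mean of $I$, starting from $u$, is

$$h(u)=\frac2\pi|\mu|\big(\log R+O(1)\big)+\frac1\pi\int\Big(\log\frac{a_k}{|u-v|}+\log\frac{a_k}{|u-\bar v|}\Big)\mu(dv).$$

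At $u=U_0$ the integral is at least $-C|\mu|$. For every $u$ it is at most $C|\mu|(1+N^{-1}\log\Lambda)$, because the discs are equally spaced and the nearest one contributes at most $C|\mu|N^{-1}\log\Lambda$. For large $N$ we have $\log\Lambda\le N$.

By the strong Markov property, $h(U_0)\le|\mu|+\mathbf P(I>|\mu|)\sup h$. We can therefore fix an absolute constant $R$ with $\mathbf P(I>|\mu|)\ge0.95$. Since $|\sigma|^2\le2$ on the discs, $I>|\mu|$ implies $O_\tau\ge\delta^2N$.

It remains to bound $\tau$ uniformly in $\kappa$. Since $b(s+ia_k)=0$, the Schwarz–Pick lemma gives $|b|\le1-c$, and hence $|\varphi'|\le C$, on the rectangle

$$\{|\operatorname{Re}u-s|\le Ra_k,\ \ a_k/2\le\operatorname{Im}u\le Ra_k\}.$$

Every point of the half-disc lies in or directly below this rectangle, and $\operatorname{Im}\varphi$ increases upward along vertical lines. Hence $\operatorname{Im}(\varphi(u)-\varphi(U_0))\le Ca_k$ on the half-disc. On the other hand, $\operatorname{Im}(\varphi(U_t)-\varphi(U_0))\ge\operatorname{Im}W_t$. So $\tau$ is at most the time at which $\operatorname{Im}W$ hits $2Ca_k$, and $\mathbf P(\tau\le t_0a_k^2)\ge0.95$ for a large absolute constant $t_0$. ∎

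**Lemma 7.** *Fix a large $N$ and $\eta>0$. If $\kappa$ is close enough to 1, then for all $k\le n$ and $U_0\in G_k^*$,*

$$\mathbf P\big(A^U_{t_0a_k^2}\ge\eta a_k\big)\le1/20.$$

**Proof.** Translate and rescale so that $a_k=1$ and $U_0\in G^*(i)$. Since $|\sigma|\le2$, a time change lets us replace $U$ by standard reflecting Brownian motion run for time $4t_0$. Choose $K\ge1$ so that it stays in $\{|u|<K\}$ with probability $0.99$. It starts at height at least $1/2$, so for every $h\ge0$,

$$\mathbf E\int_0^{4t_0}h(U_t)\,d\ell_t\le C\int_{\mathbb R}h(s)\,ds.\tag{11}$$

Let $j=k+J$, with $J\geq1$ to be chosen. Let $B$ be the union of the intervals $[s-a_j,s+3a_j]$, $s\in\mathcal T_j$, if $j\le n$. Let $B$ be empty otherwise.

The function $g$ is bounded, positive and harmonic, and it equals 1 at every zero of $b$. By Poisson's formula, its integral over each of these intervals is at most $Ca_j$. At most $CKN^J$ of the intervals meet $[-K,K]$. By (11), the contribution of $B\cap[-K,K]$ to $A^U$ has mean at most $CK(N/\Lambda)^J$, whatever the value of $\kappa$. Fix $J$ so that this contribution is less than $\eta/2$ with probability $0.99$.

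The set $[-K,K]\setminus B$ consists of at most $CKN^J$ intervals. On it, $|b|=1$ and

$$\frac c{K^2}\le\frac d{ds}\arg b(s)=\sum_z\frac{2\operatorname{Im}z}{|s-z|^2}\le\frac C{a_j}=C\Lambda^J.$$

The lower bound comes from the zero at $i$. For the upper bound, each level $l\le j$ contributes at most $C/a_l$. The deeper zeros, grouped by their ancestors in $\mathcal T_j$, form groups of total height at most $Ca_j$ at distance at least $a_j$ from $s$, and together they contribute at most $C/a_j$.

It follows that $\{s\in[-K,K]\setminus B:|1+b(s)|\le\varepsilon\}$ is covered by intervals of length $CK^2\varepsilon$, whose number is bounded in terms of $N,J,K$ alone. Each is hit with probability at most $C/\log(1/\varepsilon)$ when $\varepsilon$ is small. Fix $\varepsilon$ so that all of them are avoided with probability $0.99$.

On the rest of $[-K,K]\setminus B$,

$$g=\frac{1-\kappa^2}{(1-\kappa)^2+\kappa|1+b|^2}\le\frac{1-\kappa^2}{\kappa\varepsilon^2}.$$

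By (11), this last contribution is less than $\eta/2$ with probability $0.99$ once $\kappa$ is close enough to 1. ∎

To start the separation we perturb the noise at the finest level. A *control* is a predictable process $\chi$ with values $\pm1$ such that $\chi_t=1$ whenever $U_t\notin G_n^*$. Let $U$ solve (2) with $W$, and let $V$ solve (2) with the Brownian motion $W'=\int\chi\,dW$. Our controls will switch at stopping times defined by explicit rules in terms of $(U,V)$, finitely often on bounded time intervals. The pair is thus well defined.

Put $Q=\Theta(U)-\Theta(V)$. By (9), while $\chi=1$,

$$dQ=\kappa\big(b(U)-b(V)\big)\,dW-i(dA^U-dA^V).\tag{12}$$

**Lemma 8.** *One can choose $N$ and $\kappa$, independently of $n$, so that the following holds. For $0\le k\le n$, $U_0\in G_k$ and $V_0\in\overline{\mathbb H}$, there is a control for which*

$$\mathbf P\Big(\sup_{t\le t_0a_k^2}|Q_t|\ge\delta a_{k+1}\Big)\ge1/2.$$

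**Proof.** We use downward induction on $k$. We may assume that $|Q_0|<\delta a_{k+1}$. By Lemma 5, $U_0$ and $V_0$ then lie in the same disc $G^*(z)$ of level $k$.

For $k=n$, take $\chi=-1$ until $|Q|=\delta a_{n+1}$. While both processes are in $G^*(z)$, the increments of $\varphi(U)$ and $\varphi(V)$ are $W$ and $-W$. By (10), $|\varphi(U)-\varphi(V)|\le2\delta a_{n+1}$ throughout this period, so $|W|\le2\delta a_{n+1}$. For large $N$, neither process can leave $G^*(z)$ during the period. The period ends before $|W|$ reaches $3\delta a_{n+1}$, which happens by time $a_n^2$ with probability at least $1/2$.

Now let $k<n$, and let $S$ be the first time that $|Q|\ge\delta a_{k+2}$. Until time $S$ we repeat the following round. Keep $\chi=1$ until $U\in G_{k+1}$, then use the control for level $k+1$ for time $t_0a_{k+1}^2$. By recurrence, each wait is finite. Each round adds at most $t_0$ to $O$, and contains $S$ with conditional probability at least $1/2$. Hence

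$$\mathbf EO_S\le2t_0.\tag{13}$$

From time $S$ on, keep $\chi=1$. Note that $\delta a_{k+2}\le|Q_S|<\delta a_{k+1}$. Put $\rho=\delta\Lambda^{-20}a_{k+2}$. Let $S'$ be the first time from $S$ on that $|Q|\notin(\rho,\delta a_{k+1})$ or $A^U+A^V\ge\rho$. By (12) and Itô's formula, on $[S,S']$,

$$\log|Q_t|=\log|Q_S|+M_t+e_t,\qquad|e_t|\le1,$$

where $M$ is a local martingale with $M_S=0$ and

$$d\langle M\rangle=\kappa^2\frac{|b(U)-b(V)|^2}{|Q|^2}\,dt.$$

On this interval $-21\log\Lambda-1\le M\le\log\Lambda+1$, so $\mathbf E\langle M\rangle_{S'}\le C(\log\Lambda)^2$.

Whenever $U\in G_{k+1}$ during $[S,S']$, Lemma 5 puts $V$ in the corresponding larger disc. Then (10) gives $|b(U)-b(V)|\ge|Q|/(10a_{k+1})$. Thus $d\langle M\rangle\ge dO/400$. Together with (13), this gives

$$\mathbf EO_{S'}\le2t_0+C(m\log N)^2\le\delta^2N/10\tag{14}$$

for large $N$. In particular $S'<\infty$, since $O_\infty=\infty$ by recurrence.

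If $|Q_{S'}|=\rho$, then $M_{S'}\le-20\log\Lambda+1$. Since $\mathbf EM_{S'}=0$ and $M\le\log\Lambda+1$,

$$\mathbf P(|Q_{S'}|=\rho)\le\frac{\log\Lambda+1}{21\log\Lambda}\le\frac1{10}.\tag{15}$$

Fix $N$ large enough for all of the above. Then fix $\kappa$ by Lemma 7, with $\eta=\delta\Lambda^{-22}/2$. That lemma applies to both $U$ and $V$. By (14), Lemma 6, Lemma 7 and (15), each of the four events

$$O_{S'}<\delta^2N,\qquad O_{t_0a_k^2}\ge\delta^2N,\qquad A^U_{t_0a_k^2}+A^V_{t_0a_k^2}<\rho,\qquad|Q_{S'}|\ne\rho$$

has probability at least $9/10$. On their intersection, $S'<t_0a_k^2$ and $|Q_{S'}|=\delta a_{k+1}$. ∎

**Proof of Theorem 2.** Fix $N$ and $\kappa$ as in Lemma 8, and let $x_0=\varphi_\infty(u_0)\in\overline D$. For each $n$, start a pair $(U^n,V^n)$ with coefficient $\sigma_n$ at $(u_0,u_0)$. Keep $\chi=1$ until $U^n$ enters $G_0$, and then use the control of Lemma 8 with $k=0$.

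Since $|\sigma_n|\ge1-\kappa$, the entrance times are tight. The maps $\Theta$ are Lipschitz uniformly in $n$. So there are $t_1<\infty$ and $c_3>0$ such that, for all $n$,

$$\mathbf P\Big(\sup_{t\le t_1}|U^n_t-V^n_t|\ge c_3\Big)\ge1/4.\tag{16}$$

Both processes are reflecting Brownian motions run at rates between $(1-\kappa)^2$ and $4$. Hence their laws, jointly with $W$ and their local times, are tight. Also, the expected time that either spends in $\{\operatorname{Im}u\le\eta\}$ before time $t$ is at most $C_t\eta$. Since $G_n^*\subset\{\operatorname{Im}u\le2a_n\}$, it follows that $\mathbf E|W'_t-W_t|^2\to0$ as $n\to\infty$.

Let $(U,V,\ell^U,\ell^V,W)$ be a subsequential weak limit. In its natural filtration, $W$ is a Brownian motion, and $U-i\ell^U$ and $V-i\ell^V$ are martingales. Their brackets, with themselves and with $W$, pass to the limit. Indeed, the $\sigma_n$ are uniformly bounded and converge uniformly on $\{\operatorname{Im}u\ge\eta\}$, and the occupation bound controls the remaining strip. Thus the martingale

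$$U_t-u_0-i\ell^U_t-\int_0^t\sigma_\infty(U_s)\,dW_s$$

has zero bracket and vanishes, and the same holds for $V$. The occupation bound also shows that neither process spends positive time on $\mathbb R$. By continuity of the one-dimensional Skorokhod map, $\ell^U$ and $\ell^V$ increase only on $\mathbb R$.

So $U$ and $V$ solve (2) with coefficient $\sigma_\infty$ and the same $W$. By Lemma 3, $X=\varphi_\infty(U)$ and $Y=\varphi_\infty(V)$ solve (1). The event in (16) is closed, so $X\ne Y$ with probability at least $1/4$.

Finally, by Lemma 3 and the remark after (2), all solutions from $x_0$ have the same joint law with their driving Brownian motion. If one solution were a function of its Brownian motion, then $X$ and $Y$ would both equal that function of $W$. Hence there is no strong solution. ∎

Two ideas used above come from [BB2]. One is to flatten the boundary with harmonic functions. The other is to arrange that the distance between two solutions behaves like a two-dimensional Bessel process whose clock is driven by oscillations on many scales; it appears in Section 4 of that paper for an equation in a three-dimensional half-space. An earlier construction of a nondegenerate equation with no strong solution is due to Barlow [Ba]. The choice $\sigma=1+\kappa b$ with $\kappa$ near 1 was suggested by the fact that the Lyapunov exponent of [BCJ] vanishes for the exterior of a disc.
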